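\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boG}{\mathcal{G}}
\newcommand{\boH}{\mathcal{H}}
\newcommand{\boM}{\mathcal{M}}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sonic travelling waves and the Jones-Roberts branches for the Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Gross-Pitaevskii equation has non-constant travelling waves of finite energy moving exactly at the speed of sound, in every dimension $N \geq 4$. This determines the range of speeds in these dimensions, and disproves there the conjecture that all such waves are subsonic. In dimension three, we extend the existence theorem of B\'ethuel, Gravejat and Saut \cite{BGS}: orbitally stable waves exist below their critical momentum, and every large momentum is carried by a second wave. Sonic waves in dimension three are excluded only at small amplitude.
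\end{abstract}

\section{Introduction}

\subsection{Statement of the results}

We consider the Gross-Pitaevskii equation
\begin{equation}\label{GP}\tag{GP}
i \partial_t \Psi = \Delta \Psi + \Psi (1 - |\Psi|^2) \quad \text{on } \R^N \times \R,
\end{equation}
and its travelling waves $\Psi(x,t) = v(x_1 - ct, x_\perp)$, where $x_\perp = (x_2, \ldots, x_N)$ and $c \geq 0$. Their profiles solve
\begin{equation}\label{TW}\tag{TWc}
i c \partial_1 v + \Delta v + v (1 - |v|^2) = 0.
\end{equation}
The energy and the momentum are
$$E(v) = \frac12 \int |\nabla v|^2 + \frac14 \int (1 - |v|^2)^2, \qquad p(v) = \frac12 \int \langle i \partial_1 v, v - 1 \rangle,$$
where $\langle z, z' \rangle = \operatorname{Re}(\bar z z')$. The second formula is given a general meaning in Subsection \ref{momentum}. Throughout, a \emph{solution} is a finite energy solution to \eqref{TW}, normalized to tend to $1$ at infinity. Its action is $S(v) = E(v) - c p(v)$. A \emph{ground state} is a non-constant solution of least action among the non-constant solutions with the same speed $c$, and $T(c)$ denotes its action.

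The computations of Jones, Putterman and Roberts \cite{JR, JPR} raise two existence questions: which speeds occur, and which momenta?

The speed of sound is $\sqrt2$. The first conjecture of the Roberts programme, as formulated in \cite{Ma13}, is that non-constant waves exist only below this speed, and fill the subsonic range. Gravejat excluded $c > \sqrt2$ in \cite{Gr03}, and $c = \sqrt2$ in dimension two in \cite{Gr04b}. Existence for every $0 < c < \sqrt2$ is due to Mari\c{s} \cite{Ma13} for $N \geq 3$. For $N = 2$, it is due to Gui, Lai, Qin and Wei \cite{GLQW}, after the result of Bellazzini and Ruiz \cite{BR} for almost every speed. This leaves the sonic speed in dimensions $N \geq 3$. We settle all of these dimensions but one, and the answer is not the conjectured one.

\begin{theorem}\label{sonic}
Let $N \geq 4$. There exists an axisymmetric ground state of speed $c = \sqrt2$, and $T(c) \to T(\sqrt2) > 0$ as $c \uparrow \sqrt2$. Consequently, \eqref{TW} has a non-constant finite energy solution if and only if
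$$0 < c \leq \sqrt2.$$
\end{theorem}

\begin{remark}
Chiron and Mari\c{s} \cite{CM14} proved that in dimension three the ground states flatten as $c \to \sqrt2$, and converge after rescaling to solitary waves of the Kadomtsev-Petviashvili I equation. They also showed that this cannot happen for $N \geq 4$. Theorem \ref{sonic} identifies what happens instead. In \cite{Ma08}, sonic waves are excluded under an additional integrability condition at infinity, called finite momentum there. That condition is stronger than the convergence of the integral \eqref{defp} below, and our waves cannot satisfy it.
\end{remark}

We turn to the momenta. In dimension two, every positive momentum is attained \cite[Theorem 1]{BGS}. In dimension three, \cite[Theorem 2]{BGS} provides a threshold $\p_0 > 0$ with the following properties. For $0 < \p < \p_0$, the infimum of $E$ at fixed momentum $\p$ equals $\sqrt2 \p$ and is not achieved. For $\p \geq \p_0$, it is achieved by a subsonic solution $u_\p$, with $E(u_{\p_0}) = \sqrt2 \p_0$, and $E(u_\p) < \sqrt2 \p$ when $\p > \p_0$.

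The numerical diagram of \cite{JR} contains more. The lower branch crosses the line $E = \sqrt2 p$ and goes on to a cusp, where an upper branch starts. Our next two results concern the part of the diagram above this line. We set $\boH = 1 + H^1(\R^3, \C)$, and
$$d(u, v) = \| \nabla u - \nabla v \|_2 + \big\| |u|^2 - |v|^2 \big\|_2.$$

\begin{theorem}\label{lower}
Let $N = 3$. There exists a number $0 < \p_b < \p_0$ such that:\\
i) The momenta of the subsonic ground states form exactly the interval $[\p_b, + \infty)$. Those of momentum less than $\p_0$ satisfy $E > \sqrt2 p$.\\
ii) For every $\p > \p_b$, there is a non-empty set $\boG_\p$ of ground states of momentum $\p$, compact up to translations, which locally minimize $E$ at fixed momentum. This set is orbitally stable: given $\varepsilon > 0$, there is $\nu > 0$ such that every solution to \eqref{GP} with $\Psi(0) \in \boH$ and $d(\Psi(0), \boG_\p) \leq \nu$ satisfies $d(\Psi(t), \boG_\p) \leq \varepsilon$ for all $t \in \R$.
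\end{theorem}

\begin{theorem}\label{upper}
Let $N = 3$. There exist $\p_1 > \p_0$ and $\Lambda > 0$ such that, for every $\p \geq \p_1$, there is a subsonic solution $v_\p$ with
$$p(v_\p) = \p \quad \text{and} \quad E(v_\p) > \sqrt2 \p > E(u_\p).$$
As $\p \to + \infty$, we have $E(v_\p) - \sqrt2 \p \sim \Lambda / \p$, and the speed of $v_\p$ satisfies $\sqrt2 - c \sim \Lambda / \p^2$.
\end{theorem}

\begin{remark}
The continuation of the branch past $\p_0$ is raised as a problem in \cite{BGS}. Chiron and Mari\c{s} \cite{CM17} proved the stability of the global minimizers, which covers the part of the lower branch below the line $E = \sqrt2 p$. They also used local minimization in dimension two, for potentials which change sign.

The upper branch was constructed for speeds close to $\sqrt2$ in \cite{Ma13, CM14}. Since the momentum is not known to depend continuously on the speed, that construction gives an unbounded set of momenta. Theorem \ref{upper} gives all the large ones.
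\end{remark}

\begin{remark}
The picture in dimension three remains incomplete. We exclude sonic waves only when they are uniformly close to $1$ (Corollary \ref{gap}). We do not obtain the second solution for $\p_b < \p < \p_1$, we do not exclude excited states of momentum less than $\p_b$, and we do not prove that the branches are continuous curves.
\end{remark}

\subsection{Some elements in the proofs}

We write $\eta = 1 - |v|^2$ and $E = A + B$, with
$$A(v) = \frac12 \int |\nabla_\perp v|^2, \qquad B(v) = \frac12 \int |\partial_1 v|^2 + \frac14 \int \eta^2.$$
For Theorem \ref{sonic}, we let $c \uparrow \sqrt2$ along ground states, whose action stays bounded. We must show that the limit is non-constant and has finite energy. The first point follows from an asymptotic identity.

\begin{prop}\label{small}
Let $N \geq 3$, and let $v$ be a non-constant solution of speed $c \leq \sqrt2$. Then
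$$2 (\sqrt2 - c) p(v) = \big( 7 - 2N + o(1) \big) S(v),$$
where $o(1)$ tends to $0$ with $\| v - 1 \|_\infty$, uniformly in $v$ and $c$.
\end{prop}

Since $p(v)$ and $S(v)$ are positive, we deduce

\begin{cor}\label{gap}
Assume $N \geq 4$, or $N = 3$ and $c = \sqrt2$. There is $\kappa_N > 0$ such that every non-constant solution satisfies $\| v - 1 \|_\infty > \kappa_N$.
\end{cor}

The factor $7 - 2N$ is the one found for the Kadomtsev-Petviashvili equation in \cite{dBS}, and for ground states in dimensions two and three in \cite{CM14}. The second point is the main one, because the action of a solution only measures its transverse derivatives.

\begin{prop}\label{bound}
Let $N \geq 4$ and $M > 0$. There is a constant $C(M)$, independent of the speed $c \leq \sqrt2$, such that every solution with $S(v) \leq M$ satisfies $E(v) \leq C(M)$.
\end{prop}

At the sonic speed, the linearized equation has symbol $|\xi|^4 + 2 |\xi_\perp|^2$, whose homogeneous dimension near the origin is $2N - 1$. The cubic part of the action is then supercritical exactly when $N > 7/2$, as in the zero mass problem of Berestycki and Lions \cite{BL}. Bounding the energy in order to pass to the limit in the speed is also the strategy of \cite{BR, GLQW}. Those bounds involve the Morse index and concern compact intervals of subsonic speeds. Our use of the Fourier transform follows \cite{Gr04b, BGS, dL}.

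In dimension three, $A$ and $B/p$ are invariant under transverse dilations. This relates the energy at fixed momentum $\p$ to the function $c \mapsto T(c) + c \p$, whose local minima give Theorem \ref{lower}. Its local maximum near $\sqrt2$ might be a corner, so Theorem \ref{upper} requires a mountain-pass argument. As in Jeanjean's work \cite{Je} on solutions with prescribed mass, the geometry comes from a scaling which preserves the constraint.

\subsection{Outline of the paper}

Propositions \ref{small} and \ref{bound} are proved in Section \ref{solutions}. Section \ref{functionT} collects the properties of $T$, and Section \ref{compactness} contains a compactness lemma in dimension three. The theorems are proved in Section \ref{proofs}.

\section{Properties of finite energy solutions on $\R^N$}\label{solutions}

In this section, $N \geq 3$ and $c \leq \sqrt2$. Unless otherwise indicated, constants depend only on $N$.

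\subsection{Momentum and Pohozaev's identities}\label{momentum}

Let $\boE$ be the set of finite energy maps $v$ with $v - 1 \in L^{2N/(N-2)}$. Fix $\Theta \in C_c^\infty(\C, \R)$ equal to the principal argument on the disc $|z - 1| \leq 3/4$. For $v \in \boE$, set
$$\varrho = |v|, \quad \theta = \Theta(v), \quad j = \langle i v, \nabla v \rangle, \quad G = \nabla \theta - j, \quad \Omega = \{ |v - 1| > 1/2 \}.$$
The set $\Omega$ has finite measure, and $|G| \leq C (1 + |v|) |\nabla v|$. Outside $\Omega$, we have $v = \varrho e^{i \theta}$, $j = \varrho^2 \nabla \theta$ and $G = \eta \nabla \theta$. Hence $G$ is integrable, and we define
\begin{equation}\label{defp}
p(v) = \frac12 \int G_1.
\end{equation}
Up to normalization, this is the momentum of \cite{Ma13}. It agrees with the formula of the introduction when $v - 1 \in H^1$. Wherever $|v - 1| \leq \kappa \leq 1/2$, Young's inequality gives
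\begin{equation}\label{young}
|G_1| \leq \frac{\sqrt2}{1 - \kappa} \Big( \frac{|\partial_1 v|^2}{2} + \frac{\eta^2}{4} \Big).
\end{equation}
We also have $G_1 = \langle g(v), \partial_1 v \rangle$, where $g(z) = \nabla \Theta(z) - iz$ satisfies $|g(z)| \leq C (|1 - |z|^2| + |z - 1|^3)$. In dimension three, the Sobolev inequality then shows that $p$ is continuous for the distance $d$, and that
\begin{equation}\label{pB}
|p(v)| \leq C(E(v)) \, B(v)^{1/2},
\end{equation}
with a constant which is bounded when $E(v)$ is bounded.

We use the following known facts (see also \cite[Section 2]{BGS}).

\begin{lemma}[\cite{Fa, Gr03, Gr04a, Ma08}]\label{known}
A solution $v$ is smooth and belongs to $\boE$. It satisfies $|v|^2 \leq 3/2$, $\| v \|_{C^k} \leq C_k$ for every $k$, and
\begin{equation}\label{poho}
E(v) = \int |\partial_1 v|^2, \qquad S(v) = \frac{2}{N - 1} A(v).
\end{equation}
If $N = 3$ and $c < \sqrt2$, then $v \in \boH$.
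\end{lemma}

Identities \eqref{poho} may be rewritten as
\begin{equation}\label{poho2}
E = 2A + \frac12 \int \eta^2, \qquad c p - B = \frac{N - 3}{2} S.
\end{equation}
In particular, $c$, $p$ and $S$ are positive for a non-constant solution.

\subsection{Estimates for the modulus and the phase}

Taking the scalar product of \eqref{TW} with $iv$ and with $v$, we obtain
\begin{gather}
\div j = \frac{c}{2} \partial_1 \eta, \label{mass}\\
\varrho^2 \eta - \frac12 \Delta \eta = c j_1 + |\nabla v|^2. \label{bern}
\end{gather}
With $H = |\nabla v|^2 + \eta^2 - c G_1$, these equations read
$$\Delta \theta = \frac{c}{2} \partial_1 \eta + \div G, \qquad \eta - \frac12 \Delta \eta = c \partial_1 \theta + H.$$
Eliminating $\theta$ in Fourier variables gives
$$\big( |\xi|^4 + 2 |\xi|^2 - c^2 \xi_1^2 \big) \widehat\eta = 2 |\xi|^2 \widehat H + 2 c \xi_1 \, \xi \cdot \widehat G.$$
Since $c \leq \sqrt2$, it follows that
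\begin{equation}\label{fourier}
|\widehat\eta| \leq C m(\xi) \big( |\widehat H| + |\widehat G| \big), \quad \text{where} \quad m(\xi) = \frac{|\xi|^2}{|\xi|^4 + |\xi_\perp|^2}.
\end{equation}
When $\Omega$ is empty, identity \eqref{gradrho} below is due to \cite{BGS}.

\begin{lemma}\label{estimates}
Every solution satisfies $\| \partial_k v \|_{H^2} \leq C \| \partial_k v \|_2$ for $1 \leq k \leq N$. Moreover,
\begin{gather}
\int_{\R^N \setminus \Omega} |\nabla \varrho|^2 = N S + O(|\Omega|), \label{gradrho}\\
\| \nabla \eta \|_2^2 + \| D^2 \theta \|_2^2 \leq C (S + |\Omega|). \label{second}
\end{gather}
\end{lemma}

\begin{proof}
The map $w = \partial_k v \in L^2$ satisfies $|\Delta w + i c \partial_1 w| \leq C |w|$, and the first claim follows by Plancherel's formula.

The field $j - \frac{c}{2} \eta e_1$ is in $L^2$ and divergence free, so it is orthogonal to $\nabla \theta$. All the integrands are bounded on $\Omega$, whence
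$$\int_{\R^N \setminus \Omega} \varrho^2 |\nabla \theta|^2 = c p + O(|\Omega|).$$
By \eqref{poho}, $\int |\nabla v|^2 = E + 2A = cp + NS$. Subtracting gives \eqref{gradrho}, and hence the bound on $\nabla \eta$.

Outside $\Omega$, equation \eqref{mass} reads $\varrho^2 \Delta \theta = \nabla \eta \cdot (\nabla \theta + \frac{c}{2} e_1)$. Thus $|\Delta \theta| \leq C (|\nabla \eta| + \mathbf{1}_\Omega)$ on $\R^N$. Since $\| D^2 \theta \|_2 = \| \Delta \theta \|_2$, we obtain \eqref{second}.
\end{proof}

\subsection{Solutions of small amplitude: proof of Proposition \ref{small}}\label{smallproof}

Assume $\kappa = \| v - 1 \|_\infty \leq 1/2$, so that $\Omega$ is empty, and set $\delta = \sqrt2 - c$. By interpolation with the $C^2$ bound, $\eta$, $\theta$, $\nabla \eta$ and $\nabla \theta$ are all $o(1)$ in $L^\infty$. By \eqref{young} and \eqref{poho2}, $\sqrt2 (1 - \kappa) p \leq B \leq cp$, so that $\delta = o(1)$.

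Every map $\varrho e^{i \theta}$ of this kind, whether a solution or not, satisfies
\begin{equation}\label{XY}
2 (B - \sqrt2 p) = \int (\partial_1 \varrho)^2 + X - Y,
\end{equation}
where
$$X = \int \Big( \partial_1 \theta - \frac{\eta}{\sqrt2} \Big)^2, \qquad Y = \int \eta (\partial_1 \theta)^2.$$
We evaluate the three terms in turn.

\medskip\noindent\textbf{Step 1.} \emph{We have $\| D^2 \eta \|_2^2 + \| \nabla_\perp \eta \|_2^2 = o(S)$ and $\int (\partial_1 \varrho)^2 = NS + o(S)$.}

Multiply \eqref{fourier} by $(|\xi|^4 + |\xi_\perp|^2) |\widehat\eta|$ and integrate. This gives
$$\| D^2 \eta \|_2^2 + \| \nabla_\perp \eta \|_2^2 \leq C \| \nabla \eta \|_2 \big( \| \nabla H \|_2 + \| \nabla G \|_2 \big).$$
The functions $H$ and $G$ are smooth expressions in $(\eta, \nabla \eta, \nabla \theta)$ which vanish to second order at $0$. Hence
$$|\nabla H| + |\nabla G| \leq o(1) \big( |\nabla \eta| + |D^2 \eta| + |D^2 \theta| \big).$$
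The first claim follows from \eqref{second}, and the second then follows from \eqref{gradrho}.

\medskip\noindent\textbf{Step 2.} \emph{We have $X = o(S) + o(\delta p)$.}

An integration by parts gives $\int |\nabla \theta|^4 \leq C \| \theta \|_\infty^2 \| D^2 \theta \|_2^2 = o(S)$. Since also $\int |\nabla \eta|^4 = o(S)$, we get $\int |\nabla v|^4 = o(S)$. Equation \eqref{bern} reads
\begin{equation}\label{bern2}
\eta - c \partial_1 \theta = \frac{\Delta \eta}{2 \varrho^2} + \frac{|\nabla v|^2}{\varrho^2},
\end{equation}
so that $\| \eta - c \partial_1 \theta \|_2^2 = o(S)$ by Step 1. Replacing $c$ by $\sqrt2$ costs at most $C \delta^2 \| \partial_1 \theta \|_2^2 \leq C \delta^2 p$.

\medskip\noindent\textbf{Step 3.} \emph{We have $Y = 4S + o(S)$.}

Multiply \eqref{bern2} by $\eta$ and integrate. Using \eqref{gradrho} and $\| \nabla_\perp \theta \|_2^2 \leq CS$, we find
$$\int \eta^2 - 2 c p = - \frac12 \int \frac{|\nabla \eta|^2}{\varrho^4} + \int \frac{\eta |\nabla v|^2}{\varrho^2} = - 2NS + Y + o(S).$$
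By \eqref{poho} and \eqref{poho2}, the left-hand side equals $-(2N - 4) S$.

\medskip
By \eqref{poho2}, the left-hand side of \eqref{XY} is $-(N - 3) S - 2 \delta p$. By the three steps, its right-hand side is $(N - 4) S + o(S) + o(\delta p)$. This proves Proposition \ref{small}. \qed

\subsection{An upper bound for the energy: proof of Proposition \ref{bound}}

Assume $N \geq 4$ and $S(v) \leq M$, and let $\mathbb{B}$ be the unit ball. In polar coordinates $\xi = r \omega$, we have $m = (r^2 + |\omega_\perp|^2)^{-1}$, and the measure is $r^{N-1} dr \, d\omega$. Hence $m \in L^s(\mathbb{B})$ whenever $2s < 2N - 1$. In particular,
\begin{equation}\label{mLs}
m \in L^{10/3}(\mathbb{B}) \subset L^3(\mathbb{B}).
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{We have $|\Omega| \leq C(M)$.}

Let $k(x_1) = \int |\nabla_\perp v|^2 dx_\perp$. By \eqref{poho} and Lemma \ref{estimates}, $\| k \|_1 + \| k' \|_1 \leq CM$, so that $\| k \|_\infty \leq CM$. Since $N - 1 \geq 3$, the Sobolev inequality in $\R^{N-1}$ bounds the measure of the slice of $\Omega$ at $x_1$ by $C k(x_1)^{\frac{N-1}{N-3}}$. Integrating in $x_1$ gives $|\Omega| \leq C M^{\frac{N-1}{N-3}}$.

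\medskip\noindent\textbf{Step 2.} \emph{We have $\| \nabla v \|_3 \leq C(M)$.}

Set $U = \nabla \theta$. By Step 1 and \eqref{second},
$$\int \frac{|\widehat U|^2}{m} = C \big( \| D^2 \theta \|_2^2 + \| \nabla_\perp \theta \|_2^2 \big) \leq C(M).$$
Write $U = U^\flat + U^\sharp$, where $\widehat{U^\flat} = \mathbf{1}_{\mathbb{B}} \widehat U$. Then $\| U^\sharp \|_2 \leq C(M)$. The Hausdorff-Young and H\"older inequalities, with \eqref{mLs}, give
$$\| U^\flat \|_3 \leq C \| \widehat U \|_{L^{3/2}(\mathbb{B})} \leq C \| m^{1/2} \|_{L^6(\mathbb{B})} \| m^{-1/2} \widehat U \|_2 \leq C(M).$$
Since $|U|^3 \leq 8 |U^\flat|^3 + 4 \| U \|_\infty |U^\sharp|^2$, we obtain $\| \nabla \theta \|_3 \leq C(M)$. Finally, $|\nabla v| \leq C (|\nabla \theta| + |\nabla \eta| + \mathbf{1}_\Omega)$, and $\nabla \eta$ is bounded by $C(M)$ in $L^2 \cap L^\infty$.

\medskip\noindent\textbf{Step 3.} \emph{We have $\| \eta \|_3 \leq C(M)$.}

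The right-hand side of \eqref{bern} is bounded by $C |\nabla v|$. Multiplying \eqref{bern} by $\eta |\eta|$ and integrating, we get $\int \varrho^2 |\eta|^3 \leq C \| \nabla v \|_3 \| \eta \|_3^2$. Since $\varrho \geq 1/2$ outside $\Omega$, this yields $\| \eta \|_3^3 \leq C(M) (1 + \| \eta \|_3^2)$.

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}

Set $f = |\nabla v| + |\eta|$, so that $|H| + |G| \leq C (f^2 + \mathbf{1}_\Omega)$. By the Cauchy-Schwarz inequality and Steps 2 and 3,
$$\| f^2 \|_{5/4} \leq \Big( \int f^2 \Big)^{2/5} \Big( \int f^3 \Big)^{2/5} \leq C(M) E^{2/5}.$$
Using \eqref{fourier}, \eqref{mLs} and the Hausdorff-Young inequality, we deduce
$$\| \widehat\eta \|_{L^2(\mathbb{B})} \leq C \| m \|_{L^{10/3}(\mathbb{B})} \big( \| \widehat H \|_5 + \| \widehat G \|_5 \big) \leq C(M) (1 + E^{2/5}).$$
The frequencies outside $\mathbb{B}$ are controlled by $\| \nabla \eta \|_2 \leq C(M)$. The first identity in \eqref{poho2} now gives $E \leq C(M) (1 + E^{4/5})$. Since $E$ is finite, the proposition follows. \qed

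\section{Properties of the function $T(c)$}\label{functionT}

We rely on two published results, which we state in our normalization.

\begin{lemma}[\cite{Ma13}; see also {\cite[Theorem 3]{CM14}}]\label{maris}
Let $N \geq 3$ and $0 < c < \sqrt2$. There exists an axisymmetric ground state of speed $c$. Moreover, $T(c) \leq \frac{2}{N-1} A(u)$ for every non-constant $u \in \boE$ which satisfies
\begin{equation}\label{constraint}
c p(u) - B(u) = \frac{N - 3}{N - 1} A(u)
\end{equation}
and, if $N \geq 4$, $|u|^2 \leq 3/2$.
\end{lemma}

The last restriction arises because, for $N \geq 4$, the nonlinearity is modified in \cite{Ma13} at large moduli. This does not change the solutions.

\begin{lemma}[{\cite[Theorem 6]{CM14}}]\label{cm}
Let $N = 3$. There is $\Lambda > 0$ such that, for any choice of ground states $v$ of speed $c \uparrow \sqrt2$,
$$T(c) \sim 2 \sqrt{\Lambda (\sqrt2 - c)}, \qquad E(v) \sim \sqrt2 \, p(v) \sim \sqrt{\frac{2 \Lambda}{\sqrt2 - c}}.$$
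\end{lemma}

The scaling arguments in the next two lemmas are in the manner of \cite{Ma13, CM14}. We write $D_\sigma u(x) = u(x_1, x_\perp / \sigma)$. This dilation multiplies $A$ by $\sigma^{N-3}$, and both $B$ and $p$ by $\sigma^{N-1}$.

\begin{lemma}\label{Thigh}
Let $N \geq 4$. Then $T$ is non-increasing on $(0, \sqrt2)$, and $T(\sqrt2 -) \leq S(w)$ for every non-constant sonic solution $w$.
\end{lemma}

\begin{proof}
Let $w$ be a non-constant solution of speed $c_1 \leq \sqrt2$, and let $c < \sqrt2$ satisfy $c p(w) > B(w)$. By \eqref{poho2}, the map $D_\sigma w$ satisfies \eqref{constraint} for
$$\sigma^2 = \frac{c_1 p(w) - B(w)}{c p(w) - B(w)}.$$
Hence $T(c) \leq \sigma^{N-3} S(w)$. It remains to note that $\sigma \leq 1$ if $c \geq c_1$, and that $\sigma \to 1$ as $c \to c_1$.
\end{proof}

\begin{lemma}\label{Tthree}
Let $N = 3$ and $0 < c < \sqrt2$.\\
i) If $u \in \boH$ is non-constant and $B(u) \leq c p(u)$, then $A(u) \geq T(c)$. In particular, $T$ is non-increasing.\\
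ii) If $v$ is a ground state of speed $c$, then $T(c + h) \leq T(c) - p(v) h + O(h^2)$ as $h \to 0$.
\end{lemma}

\begin{proof}
The map $u^\lambda(x) = u(x_1 / \lambda, x_\perp)$ satisfies $A(u^\lambda) = \lambda A(u)$, $p(u^\lambda) = p(u)$ and
$$B(u^\lambda) = \frac{1}{2 \lambda} \int |\partial_1 u|^2 + \frac{\lambda}{4} \int (1 - |u|^2)^2.$$
In case i), $B(u^\lambda) = c p(u)$ for some $\lambda \leq 1$, and Lemma \ref{maris} applies. In case ii), $B(v) = c p(v)$, and the derivative of $B(v^\lambda)$ at $\lambda = 1$ is $-A(v)$ by \eqref{poho}. Hence $B(v^\lambda) = (c + h) p(v)$ for some $\lambda = 1 - h p(v) / A(v) + O(h^2)$, and $T(c + h) \leq \lambda A(v) = \lambda T(c)$.
\end{proof}

\section{Compactness in dimension three}\label{compactness}

Let $N = 3$. For $u \in \boH$ with $p(u) > 0$, and for $\q > 0$, set
$$R(u) = \frac{B(u)}{p(u)}, \qquad \Phi_\q(u) = A(u) + \q R(u).$$
These functionals are smooth and invariant under the dilations $D_\sigma$. On the set $\boM_\q = \{ u \in \boH : p(u) = \q \}$, we have
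\begin{equation}\label{dPhi}
\Phi_\q(u) = E(u), \qquad d\Phi_\q(u) = dE(u) - R(u) \, dp(u).
\end{equation}
A critical point of $\Phi_\q$ in $\boM_\q$ is therefore a solution of speed $R(u)$. Differentials are measured in $H^{-1}$.

\begin{lemma}\label{C2}
Given $M > 0$, there are $\tau_0, C > 0$ with the following property. If $u \in \boH$, $E(u) \leq M$ and $p(u) \geq 1/M$, then on the $H^1$-ball of centre $u$ and radius $\tau_0$, the momentum is positive, and the first two differentials of $A$ and $R$ are bounded by $C$.
\end{lemma}

\begin{proof}
We have $1 - |u + h|^2 = \eta - 2 \langle u, h \rangle - |h|^2$, where $\eta = 1 - |u|^2$, and
$$\| \langle u, h \rangle \|_2^2 \leq \int (1 + |\eta|) |h|^2 \leq C(M) \| h \|_{H^1}^2.$$
Also $p(u + h) = p(u) + \int \langle i \partial_1 u, h \rangle + p(1 + h)$. Thus $A(u + h)$, $B(u + h)$ and $p(u + h)$ are polynomials in $h \in H^1$ whose coefficients are bounded in terms of $M$.
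\end{proof}

\begin{lemma}\label{PS}
Let $u_n \in \boH$ satisfy $p(u_n) \to \q > 0$, $R(u_n) \to c \in (0, \sqrt2)$, $A(u_n) \to A_\infty$ and $dE(u_n) - R(u_n) \, dp(u_n) \to 0$. Assume that
$$A_\infty < T(c) + T(c') \quad \text{for some } c' \in (c, \sqrt2).$$
Then there is a solution $v$ of speed $c$ with $p(v) = \q$ and $T(c) \leq A(v) \leq A_\infty$. If $A_\infty \leq T(c)$, then $d(u_n, v) \to 0$ up to translations and a subsequence.
\end{lemma}

\begin{proof}
The energies are bounded, so $w_n = u_n - 1$ is bounded in $L^6$. Choose $0 < \kappa \leq 1/2$ with $c < \sqrt2 (1 - \kappa)$, and let $\Omega_n = \{ |w_n| > \kappa \}$. By \eqref{young} and H\"older's inequality,
$$p(u_n) \leq \frac{B(u_n)}{\sqrt2 (1 - \kappa)} + C \big( |\Omega_n|^{1/2} + |\Omega_n|^{1/3} \big).$$
Hence $\liminf |\Omega_n| > 0$.

By Lieb's lemma \cite{Li}, a bounded sequence in $H^1$ which exceeds a fixed positive level on sets of measure bounded below has translates with a non-zero weak limit along a subsequence. We apply it to $(|w_n| - \kappa/2)_+$. We may thus assume that $w_n \to w \neq 0$ in $L^4_{\rm loc}$, and that $\nabla w_n \rightharpoonup \nabla w$ in $L^2$. Then $v = 1 + w$ is a non-constant solution of speed $c$. In particular, $w \in H^1 \cap L^\infty$, $B(v) = c p(v)$ and $A(v) \geq T(c)$.

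Set $z_n = w_n - w$ and $r_n = 1 + z_n \in \boH$. We have
\begin{gather*}
p(u_n) = p(v) + p(r_n) + \int \langle i \partial_1 z_n, w \rangle,\\
1 - |u_n|^2 = (1 - |v|^2) + (1 - |r_n|^2) - 2 \langle z_n, w \rangle.
\end{gather*}
The integral tends to $0$ by weak convergence. Moreover $\langle z_n, w \rangle \to 0$ in $L^2$, because $z_n$ is bounded in $L^6$ and tends to $0$ in $L^2_{\rm loc}$, while $w \in L^3 \cap L^\infty$. It follows that $1 - |r_n|^2 \rightharpoonup 0$ in $L^2$. Each of the functionals $F = A, B, p$ therefore satisfies $F(u_n) = F(v) + F(r_n) + o(1)$, and so
$$B(r_n) - c p(r_n) \to 0, \qquad A(r_n) \to A_\infty - A(v) < T(c').$$
By Lemma \ref{Tthree} i), $B(r_n) \geq c' p(r_n)$ for large $n$. Since $c' > c$ and $B \geq 0$, both $B(r_n)$ and $p(r_n)$ tend to $0$. Hence $p(v) = \q$. If $A_\infty \leq T(c)$, then also $A(r_n) \to 0$, which gives $d(u_n, v) \to 0$.
\end{proof}

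\section{Proof of the main theorems}\label{proofs}

\subsection{The sonic speed: proof of Theorem \ref{sonic}}

Let $c_n \uparrow \sqrt2$, and let $v_n$ be ground states of speed $c_n$, symmetric about the $x_1$-axis. Their actions are bounded by Lemma \ref{Thigh}, so their energies are bounded by Proposition \ref{bound}.

By Corollary \ref{gap}, after a translation along the axis, there is a point $y_n$ in the hyperplane $x_1 = 0$ with $|v_n(y_n) - 1| \geq \kappa_N$. By the gradient bound and the symmetry, $|v_n - 1| \geq \kappa_N / 2$ on a neighbourhood of fixed width of the sphere $\{ x_1 = 0, |x_\perp| = |y_n| \}$. Since $v_n - 1$ is bounded in $L^{2N/(N-2)}$, the points $y_n$ stay bounded.

By Lemma \ref{known}, a subsequence converges in $C^\infty_{\rm loc}$ to an axisymmetric map $v \not\equiv 1$, which solves \eqref{TW} with $c = \sqrt2$. By Fatou's lemma, $v \in \boE$, so $v$ is a non-constant sonic solution. For any non-constant sonic solution $w$, identity \eqref{poho} and Lemma \ref{Thigh} give
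$$0 < S(v) = \frac{2}{N - 1} A(v) \leq \liminf_{n \to \infty} \frac{2}{N - 1} A(v_n) = T(\sqrt2 -) \leq S(w).$$
Hence $v$ is a ground state, and $T(\sqrt2) = T(\sqrt2 -)$. The last statement follows from Lemma \ref{maris}, from \eqref{poho2} for $c = 0$, and from \cite{Gr03} for $c > \sqrt2$. \qed

\subsection{The lower branch: proof of Theorem \ref{lower}}

Let $\p_b$ be the infimum of the momenta of the subsonic ground states.

\medskip\noindent\textbf{Step 1.} \emph{The number $\p_b$ is positive and attained.}

Take ground states $v_n$ with $p(v_n) \to \p_b$, whose speeds $c_n$ converge to some $c$. Lemma \ref{cm} shows that $c < \sqrt2$. By \eqref{poho} and \eqref{poho2}, $T(c_n) = A(v_n) \leq B(v_n) = c_n p(v_n)$. Since $T$ is positive and non-increasing, this forces $c > 0$ and $\p_b > 0$. By Lemma \ref{Tthree} ii), $\limsup T(c_n) \leq T(c)$. Lemma \ref{PS} then gives a ground state of momentum $\p_b$.

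\medskip\noindent\textbf{Step 2.} \emph{We have $\p_b < \p_0$.}

Let $c_0 < \sqrt2$ be the speed of $u_{\p_0}$. Then $T(c_0) \leq S(u_{\p_0}) = (\sqrt2 - c_0) \p_0$. If $\p_b \geq \p_0$, Lemma \ref{Tthree} ii) gives $T' \leq - \p_0$ at every point of differentiability. Since $T$ is monotone, we get
$$T(c) \leq T(c_0) - \p_0 (c - c_0) \leq \p_0 (\sqrt2 - c) \quad \text{for } c_0 < c < \sqrt2.$$
This contradicts Lemma \ref{cm}.

\medskip\noindent\textbf{Step 3.} \emph{Local minimization.}

Fix $\p > \p_b$, and a ground state of momentum less than $\p$. Let $c_\sharp < \sqrt2$ be its speed, and set
$$\mathcal{O} = \{ u \in \boH : p(u) > 0, \ R(u) < c_\sharp \}, \qquad F(c) = T(c) + c \p.$$
On $\mathcal{O}$, Lemma \ref{Tthree} i) gives $\Phi_\p(u) \geq F(R(u))$, with equality for ground states. Hence
$$e := \inf_{\mathcal{O} \cap \boM_\p} E = \inf_{\mathcal{O}} \Phi_\p = \inf_{0 < c < c_\sharp} F(c) < F(c_\sharp),$$
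where the last inequality comes from Lemma \ref{Tthree} ii) with $h < 0$. Let $\boG_\p$ be the set of minimizers of $E$ on $\mathcal{O} \cap \boM_\p$. By \eqref{dPhi}, any such minimizer $u$ is a solution of speed $c = R(u)$. It is a ground state, because $A(u) = e - c \p \leq T(c)$.

We claim that if $u_n \in \mathcal{O}$, $p(u_n) \to \p$ and $E(u_n) \to e$, then a subsequence of translates converges for $d$ to an element of $\boG_\p$. We may assume that $R(u_n) \to c$. Then $c > 0$ by \eqref{pB}. Also $c < c_\sharp$, since $A(u_n) \geq T(c_\sharp)$ and $e < F(c_\sharp)$. By Lemma \ref{C2}, there is $\tau > 0$ such that, for large $n$ and $\| h \|_{H^1} \leq \tau$, we have $u_n + h \in \mathcal{O}$ and
$$e \leq \Phi_\p(u_n) + d\Phi_\p(u_n) h + C \| h \|_{H^1}^2.$$
As $\Phi_\p(u_n) \to e$, it follows that $d\Phi_\p(u_n) \to 0$, and so $dE(u_n) - R(u_n) \, dp(u_n) \to 0$. Finally, $A(u_n) \to e - c \p \leq T(c)$, and Lemma \ref{PS} proves the claim.

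Thus $\boG_\p$ is non-empty and compact up to translations. Its elements are local minimizers, since $\mathcal{O}$ is open for $d$. With Steps 1 and 2, this proves i), the inequality $E > \sqrt2 p$ below $\p_0$ being a consequence of \cite[Theorem 2]{BGS}.

\medskip\noindent\textbf{Step 4.} \emph{Orbital stability.}

We follow the argument of Cazenave and Lions \cite{CL}. Equation \eqref{GP} is globally well-posed in $\boH$, and conserves $E$ and $p$ (see \cite{BS, CM17}). Let $\Psi_n$ be solutions with $d(\Psi_n(0), \boG_\p) \to 0$. By compactness and continuity, $E(\Psi_n) \to e$ and $p(\Psi_n) \to \p$, and $\Psi_n(0) \in \mathcal{O}$ for large $n$.

If $R(\Psi_n(t)) = c_\sharp$ at some time, then $E(\Psi_n) \geq T(c_\sharp) + c_\sharp p(\Psi_n)$. The right-hand side tends to $F(c_\sharp) > e$, so this is impossible for large $n$. Hence $\Psi_n(t)$ stays in $\mathcal{O}$. By the claim in Step 3, $d(\Psi_n(t_n), \boG_\p) \to 0$ for any times $t_n$. \qed

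\subsection{The upper branch: proof of Theorem \ref{upper}}

In this subsection, $o(1)$ refers to the limit $\p \to + \infty$, and is uniform in the other parameters. Let $\Lambda$ be given by Lemma \ref{cm}, and set $\alpha = \Lambda / \p$. For $u \in \boH$ with $p(u) > 0$, define
$$a(u) = \frac{A(u)}{\alpha}, \qquad b(u) = \frac{\p (\sqrt2 - R(u))}{\alpha}, \qquad \phi_t(u) = a(u) - t b(u).$$
Thus $\alpha \phi_t = \Phi_{t \p} - \sqrt2 t \p$. By Lemma \ref{cm},
\begin{equation}\label{Tb}
T \big( \sqrt2 - \Lambda b / \p^2 \big) = \big( 2 \sqrt{b} + o(1) \big) \alpha \quad \text{for } 0 < b \leq 2.
\end{equation}
Lemma \ref{Tthree} i) then gives
\begin{equation}\label{floor}
a(u) \geq 2 \sqrt{b(u)} - o(1) \quad \text{if } 0 < b(u) \leq 2.
\end{equation}
If a solution $v$ satisfies $E(v) \leq C \p$ and $A(v) \leq C / \p$, the anisotropic Sobolev inequality gives
$$\| v - 1 \|_6^3 \leq C \| \partial_1 v \|_2 \| \partial_2 v \|_2 \| \partial_3 v \|_2 \leq C \p^{-1/2}.$$
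By the gradient bound, $\| v - 1 \|_\infty = o(1)$, so that Subsection \ref{smallproof} applies to $v$.

Let $\Gamma$ be the set of continuous paths $\gamma : [0, 1] \to \boM_\p$ such that
$$b(\gamma(0)) < 1 < b(\gamma(1)), \qquad \phi_{1/2}(\gamma(0)) \leq \frac54, \qquad \phi_2(\gamma(1)) \leq - \frac12,$$
and set
$$\mu = \inf_{\gamma \in \Gamma} \max_{0 \leq s \leq 1} \phi_1(\gamma(s)).$$
For large $\p$, inequality \eqref{floor} shows that every $\gamma \in \Gamma$ satisfies
\begin{equation}\label{ends}
b(\gamma(0)) < 3/4 \quad \text{and} \quad b(\gamma(1)) > 5/4.
\end{equation}
Indeed, $2 \sqrt{b} - b/2 \geq \sqrt3 - 3/8 > 5/4$ on $[3/4, 1]$, and $2 \sqrt{b} - 2b \geq \sqrt5 - 5/2 > -1/2$ on $[1, 5/4]$.

\medskip\noindent\textbf{Step 1.} \emph{We have $\mu = 1 + o(1)$.}

Every path in $\Gamma$ meets $\{ b = 1 \}$, so $\mu \geq 1 - o(1)$ by \eqref{floor}. For the upper bound, take a ground state $v = \varrho e^{i \theta}$ of speed $\sqrt2 - \Lambda / \p^2$. Then $S = S(v) \sim 2 \alpha$, $p(v) \sim \p$ and $\| v - 1 \|_\infty = o(1)$. For $1/2 \leq s \leq 3/2$, set
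$$\eta_s(x) = s^2 \eta(s x_1, x_\perp), \qquad \theta_s(x) = s \theta(s x_1, x_\perp), \qquad v_s = \sqrt{1 - \eta_s} \, e^{i \theta_s}.$$
This is a continuous path in $\boH$, with $p(v_s) = s^3 p(v)$. Since $\| \nabla_\perp \eta \|_2^2 = o(S)$, we have $A(v_s) = s S + o(S)$. By \eqref{XY} and the three steps of Subsection \ref{smallproof},
$$2 \big( B(v_s) - \sqrt2 p(v_s) \big) = 3 s^5 S + s^3 X - s^5 Y + o(S) = - s^5 S + o(S).$$
Therefore $a(v_s) = 2s + o(1)$ and $b(v_s) = s^2 + o(1)$. Dilating each $v_s$ into $\boM_\p$ changes neither $a$ nor $b$. After reparametrization, we obtain a path in $\Gamma$ along which $\phi_1 = 2s - s^2 + o(1) \leq 1 + o(1)$.

\medskip
We now introduce the set
$$Z = \{ u \in \boM_\p : 1/3 \leq b(u) \leq 2, \ \phi_1(u) \leq \mu + 1/\p \},$$
on which $E \leq C \p$. For $u \in Z$, let $I(u) = [1/2, 1]$ if $b(u) \leq 3/4$, let $I(u) = [1, 2]$ if $b(u) \geq 5/4$, and let $I(u) = \{ 1 \}$ otherwise.

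\medskip\noindent\textbf{Step 2.} \emph{For every large $\p$, there are $u_n \in Z$ and $t_n \in I(u_n)$ with $d\phi_{t_n}(u_n) \to 0$.}

Suppose instead that $\| d\phi_t(u) \| \geq \kappa > 0$ for all $u \in Z$ and $t \in I(u)$. For fixed $u$, the $H^1$-gradients of $\phi_t$, $t \in I(u)$, form a segment. Its element of least norm provides a unit vector $h \in H^1$ such that
\begin{equation}\label{descent}
d\phi_t(u) h \leq - \kappa \quad \text{for all } t \in I(u).
\end{equation}

Take $\gamma \in \Gamma$ with $\max \phi_1(\gamma) \leq \mu + \varepsilon$, where $\varepsilon \leq 1/\p$. We stop $\gamma$ at the first time when $b = 2$, if there is one. We then start it at the last earlier time when $b = 1/3$, if there is one. At such points we have, respectively,
$$\phi_2 = \phi_1 - 2 \leq -1/2 \quad \text{and} \quad \phi_{1/2} = \phi_1 + 1/6 \leq 5/4.$$
After reparametrization, we may thus assume that $\gamma \in \Gamma$ takes its values in $Z$.

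By \eqref{ends}, \eqref{descent} and a partition of unity on $[0, 1]$, there is a continuous map $h : [0, 1] \to H^1$, with $\| h(s) \|_{H^1} \leq 1$, such that
$$d\phi_1(\gamma(s)) h(s) \leq - \kappa/2, \quad d\phi_{1/2}(\gamma(0)) h(0) \leq - \kappa, \quad d\phi_2(\gamma(1)) h(1) \leq - \kappa.$$
By Lemma \ref{C2}, there is $\tau > 0$, depending only on $\p$ and $\kappa$, such that replacing $\gamma$ by $\gamma + \tau h$ has the following effects. The momentum stays positive, $b$ changes by less than $1/4$, the values of $\phi_{1/2}$ at $s = 0$ and of $\phi_2$ at $s = 1$ decrease, and $\phi_1$ decreases everywhere by at least $\kappa \tau / 4$.

Dilating back into $\boM_\p$, which is a continuous operation, we obtain a path in $\Gamma$ with $\max \phi_1 \leq \mu + \varepsilon - \kappa \tau / 4$. This is a contradiction for small $\varepsilon$.

\medskip\noindent\textbf{Step 3.} \emph{Conclusion.}

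Along a subsequence, $t_n \to t$, $b(u_n) \to b \in [1/3, 2]$, and $A(u_n) \to A_\infty \leq (1 + b + o(1)) \alpha$. Set $c = \sqrt2 - \Lambda b / \p^2$ and $c' = \sqrt2 - \Lambda b / (4 \p^2)$. Since $1 + b < 3 \sqrt{b}$ on $[1/3, 2]$, estimate \eqref{Tb} gives $A_\infty < T(c) + T(c')$ for large $\p$.

The maps $D_{\sqrt{t_n}} u_n$ have momentum $t_n \p$. By \eqref{dPhi} and the invariance of $\Phi_{t_n \p}$ under dilations, they satisfy the assumptions of Lemma \ref{PS}. We obtain a solution $v$ of speed $c$ with
$$p(v) = t \p, \qquad \big( 2 \sqrt{b} - o(1) \big) \alpha \leq A(v) \leq \big( 1 + b + o(1) \big) \alpha.$$
In particular $A(v) \leq C / \p$ and $E(v) \leq C \p$. Proposition \ref{small} applies, and gives $A(v) = S(v) = (2tb + o(1)) \alpha$. Hence
\begin{equation}\label{final}
2 \sqrt{b} - o(1) \leq 2 t b \leq 1 + b + o(1).
\end{equation}
If $t < 1$, then $1/3 \leq b \leq 3/4$ by the definition of $I$, and the first inequality fails for large $\p$. If $t > 1$, then $b \geq 5/4$, and the second one fails. So $t = 1$, that is, $p(v) = \p$.

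Now \eqref{final} gives $b = 1 + o(1)$. Therefore $\sqrt2 - c \sim \Lambda / \p^2$, and
$$E(v) - \sqrt2 \p = S(v) - (\sqrt2 - c) \p = (2b - b + o(1)) \alpha \sim \frac{\Lambda}{\p}.$$
The map $v_\p = v$ has all the required properties. \qed

\end{document}
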